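# Witten's conjecture without the simple type hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feehan and Leness deduced Witten's relation between the Donaldson and Seiberg–Witten invariants from the SO(3)-monopole cobordism, for four-manifolds of Seiberg–Witten simple type. We remove the simple type hypothesis. Their cobordism formula implies a formula of Moore–Witten type for every closed four-manifold with $b_1=0$ and odd $b^+\ge3$. The formula is explicit up to one power series, which has constant term 1 and depends only on $b^+$. It follows that the two notions of simple type are equivalent and that the two sets of basic classes always coincide. It also follows that the Donaldson invariants determine the Seiberg–Witten invariants of every dimension, summed over torsion, by an explicit rule.

## 1. Introduction

### Notation

A four-manifold $X$ is *standard* if it is closed, connected, oriented and smooth, with $b_1=0$ and odd $b^+\ge3$. We fix a homology orientation and use the conventions of [FL1]. Let $\sigma$ be the signature, and put
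$$\chi=\tfrac12(b^++1),\qquad c_1^2=8\chi+\sigma,\qquad c=\chi-c_1^2 .$$
Thus $\chi$ is the number called $\chi_h$ in [FL1].

We identify $V_X=H_2(X;\mathbb C)$ with $H^2(X;\mathbb C)$ and write $Q(h)=h\cdot h$. Let $\operatorname{Char}(X)$ be the set of characteristic vectors of $H^2(X;\mathbb Z)/\text{torsion}$. For $K\in\operatorname{Char}(X)$ and $w\in H^2(X;\mathbb Z)$ put
$$k(K)=\tfrac18(K^2-c_1^2)\in\mathbb Z,\qquad \varepsilon(w,K)=(-1)^{(w^2+w\cdot K)/2}.$$

Let $SW_X(K)$ be the sum of the Seiberg–Witten invariants of the spin$^c$ structures whose first Chern class is $K$ modulo torsion. Their moduli spaces have dimension $2k(K)$. We call $K$ *basic* if $SW_X(K)\ne0$. We say that $X$ has *SW simple type* if $k(K)=0$ for every basic $K$. These are the usual notions when $H_1(X;\mathbb Z)=0$. In general, only these sums enter Witten's formula, and the usual simple type condition implies ours.

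The Donaldson invariant $D^w_X$ is a linear function on $\mathbb C[x]\otimes\operatorname{Sym}V_X$, where $x$ is the point class. The number $D^w_X(h^nx^m)$ vanishes unless
$$n+2m\equiv -w^2-3\chi \pmod 4. \tag{1}$$
The *order* of $X$ is the least $r\geq 0$ such that $D^w_X((x^2-4)^rz)=0$ for all $w$ and $z$. *KM simple type* means order at most 1.

Witten's conjecture [W], in the form stated in [FL5], says that the two simple type conditions are equivalent, and that when they hold,
$$D^w_X\big((1+\tfrac x2)e^h\big)=2^{2-c}e^{Q(h)/2}\sum_K\varepsilon(w,K)SW_X(K)e^{K\cdot h}. \tag{2}$$

### Previous results

Formula (2) was proved for elliptic surfaces by Fintushel and Stern [FS3], and for projective surfaces by Göttsche, Nakajima and Yoshioka [GNY].

The results for general smooth manifolds rest on the *SO(3)-monopole cobordism formula*, stated as (CF) in §2. Feehan and Leness proved it in [FL2, Theorem 1], assuming a hypothesis on local gluing maps.

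- Kronheimer and Mrowka [KM] deduced (2) from (CF) for a restricted class of manifolds.
- Feehan and Leness [FL1] deduced it for manifolds of SW simple type that are abundant or satisfy $c_1^2\ge\chi-3$.
- The strongest previous result is in [FL3, FL4]. There Feehan and Leness obtain KM simple type and (2) for all standard manifolds of SW simple type. Besides (CF), they use a second relation coming from the monopole cobordism.

All these results concern manifolds of simple type. Without that assumption, certain low-degree Donaldson invariants were computed in [FL6], and Moore and Witten [MW] predicted a general formula by physical arguments (see also [GZ]). The introduction of [FL1] notes that its method does not reach this case, because there are no examples from which to read off the coefficients. To my knowledge, even the implication from KM simple type to SW simple type has not been deduced from (CF).

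### New results

Let $\theta_3=\sum_{j\in\mathbb Z}p^{j^2}$, $\theta_4=\sum_{j\in\mathbb Z}(-p)^{j^2}$ and $q=p^2$. Define four power series in $q$:
$$\psi=\sum_{j\ge0}q^{j(j+1)/2},\qquad \omega=\frac1{\theta_3\theta_4}=1+4q+\cdots,$$
$$u=\frac{\theta_3^2}{\theta_4^2}+\frac{\theta_4^2}{\theta_3^2}=2+64q+\cdots,\qquad T=\omega^2\Big(\frac12+\frac{4q}{\psi}\frac{d\psi}{dq}\Big)=\frac12+8q+\cdots .$$
Square brackets will denote extraction of a coefficient.

**Theorem A.** *Assume* (CF). *For each integer $\chi\ge2$ there is a series $G_\chi\in1+q\,\mathbb C[[q]]$ with the following property. For every standard $X$ with $b^+=2\chi-1$, all $w$ and $h$, and all $n,m\geq 0$ satisfying* (1),
$$\frac{D^w_X(h^nx^m)}{n!}=2^{2-c}\sum_K\varepsilon(w,K)\,SW_X(K)\,\big[t^nq^{k(K)}\big]\Big(G_\chi\,\psi^{\sigma}u^m\,e^{\,t\omega K\cdot h+t^2TQ(h)}\Big).$$

The consequences below do not involve $G_\chi$. Muñoz attached to $D^w_X$ polynomials $P^w_K(h,\lambda)$, recalled in (5). The *Donaldson basic classes* are the $K$ with $P_K^w\neq0$. For manifolds of KM simple type these are the Kronheimer–Mrowka basic classes.

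**Corollary B.** *Assume* (CF), *and let $X$ be any standard four-manifold.*

*(a) The Donaldson and Seiberg–Witten basic classes coincide. For a basic class $K$, the degree of $P^w_K$ in $\lambda$ is exactly $k=k(K)$, and*
$$SW_X(K)=\varepsilon(w,K)\,2^{\,c-1-6k}\,\partial_\lambda^{k}P^w_K .$$

*(b) If there are no basic classes, all Donaldson invariants vanish. Otherwise the order of $X$ is $\kappa+1$, where $\kappa$ is the maximum of $k(K)$ over the basic classes. In particular, $X$ has KM simple type if and only if it has SW simple type.*

*(c) With $\kappa$ as in (b),*
$$D^w_X\big((x^2-4)^\kappa(1+\tfrac x2)e^h\big)=2^{2-c+8\kappa}e^{Q(h)/2}\sum_{k(K)=\kappa}\varepsilon(w,K)SW_X(K)e^{K\cdot h}.$$

The case $\kappa=0$ recovers the main results of [FL1] and [FL3]. Part (a) also shows that Muñoz's order of finite type of a basic class equals the dimension of the corresponding Seiberg–Witten moduli space, as he anticipated in [Mu2].

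We also remove the simple type hypothesis from the bound on the number of basic classes, conjectured by Fintushel and Stern and obtained in [FL4, Corollary 1.2].

**Theorem C.** *Assume* (CF). *If a standard four-manifold has exactly $\beta\ge1$ basic classes, then one of them satisfies $K^2\ge\chi-\beta-1$.*

**What is not proved.** Like the main theorem of [FL1], these results are deductions from (CF); we do not prove the gluing hypothesis behind it. Moore and Witten predict a specific series in place of $G_\chi$, and we compute only its constant term. No standard manifold of non-simple type is known, and we do not decide whether one exists. Corollary B shows that this question is the same in the two theories.

**Method.** Comparing manifolds through the universal coefficients of (CF) is the strategy of [KM, FL1]. Constraining such coefficients with the blow-up formula goes back to Göttsche [G], and the theta-function form of the blow-up formula is familiar from [GZ, MW].

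The new step is to isolate one pair $\pm K$ in (CF). We do this by blowing up many times and working in high degree on the null cone of $\Lambda^\perp$. Muñoz's structure theorem then recovers the contribution of $K$ in all degrees. A manifold of non-simple type can thus be compared with its own blow-ups, so no examples of such manifolds are needed.

## 2. The results we use

### 2.1. The cobordism formula

The following is the conclusion of [FL2, Theorem 1], in our notation. It has no simple type hypothesis.

**(CF)** *Let $X$ be standard, and let $w,\Lambda\in H^2(X;\mathbb Z)$ satisfy $w-\Lambda\equiv w_2(X) \pmod 2$. Let $n,m\ge0$ satisfy* (1) *and $n+2m<I(\Lambda):=\Lambda^2-3\chi-\sigma$. Then*
$$D^w_X(h^nx^m)=\sum_K(-1)^{(w-\Lambda+K)^2/4}SW_X(K)\sum_{0\le i\le\min(\ell,\,n/2)}f_i(K\cdot h,\Lambda\cdot h)\,Q(h)^i .$$
*Here $4\ell=n+2m+(K-\Lambda)^2+3\chi$. The polynomial $f_i$ is homogeneous of degree $n-2i$, and its coefficients are universal functions of $n,m,\chi,\sigma,K^2,\Lambda^2,K\cdot\Lambda$.*

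This is a polynomial identity in $h$, so it holds for complex $h$. Since $w-\Lambda$ is characteristic, $w^2\equiv\sigma-\Lambda^2\pmod4$. The two conditions on $n,m$ therefore say that
$$I(\Lambda)-n-2m\in4\mathbb Z_{>0}. \tag{3}$$

The vector $v=(w-\Lambda+K)/2$ is integral, so $v^2\equiv K\cdot v\pmod 2$. Hence the sign in (CF) is $\varepsilon(w,K)(-1)^{(K^2-K\cdot\Lambda-w^2)/2}$. The last factor depends only on $\sigma,K^2,\Lambda^2$ and $K\cdot\Lambda$. So there are universal functions $a_{n,m}$ such that, whenever $w-\Lambda\equiv w_2(X)$, (3) holds, and $Q(h)=\Lambda\cdot h=0$,
$$D^w_X(h^nx^m)=\sum_K\varepsilon(w,K)\,SW_X(K)\,a_{n,m}(\chi,\sigma,K^2,\Lambda^2,K\cdot\Lambda)\,(K\cdot h)^n. \tag{4}$$

Theorem A uses only (4). Theorem C also uses that $a_{n,m}=0$ when $\ell<0$. The remaining inputs are unconditional.

### 2.2. Muñoz's structure theorem

By [Mu1, Theorem 6], for every standard $X$ and every $w$ there is a decomposition $D^w_X=D^w_++D^w_-$ with
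$$D^w_+(e^{h+\lambda x})=e^{Q(h)/2+2\lambda}\sum_{K\in\operatorname{Char}(X)}P^w_K(h,\lambda)\,e^{K\cdot h}. \tag{5}$$
The $P^w_K$ are polynomials, almost all zero. The functional $D^w_\pm$ vanishes on the multiples of some power of $x\mp2$. This last property determines the decomposition, because $x-2$ and $x+2$ are coprime.

The grading (1) gives $D^w_-(e^{h+\lambda x})=i^{\,w^2+3\chi}D^w_+(e^{ih-\lambda x})$; see [Mu1, Remark 7]. It also gives
$$D^w_X(h^nx^m)=2D^w_+(h^nx^m)\ \text{ if (1) holds},\qquad P^w_{-K}(-h,\lambda)=(-1)^{w^2+\chi}P^w_K(h,\lambda). \tag{6}$$

### 2.3. The blow-up formula for Donaldson invariants

Let $\widetilde X=X\#\overline{\mathbb{CP}}{}^2$, with exceptional class $E$. Fintushel and Stern [FS1, §§3–4] proved that for $s\in\{0,1\}$ and $z\in\mathbb C[x]\otimes\operatorname{Sym}V_X$,
$$D^{w+sE}_{\widetilde X}(z\,e^{tE})=D^w_X\big(z\,B_s(x,t)\big). \tag{7}$$
As they note, simple connectivity is not needed. The series $B_s\in\mathbb Q[x][[t]]$ are
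$$B_0=e^{-xt^2/6}\sigma_W^*(t),\qquad B_1=e^{-xt^2/6}\sigma_W(t).$$
Here $\sigma_W$ is the Weierstrass sigma function with $g_2=4(x^2/3-1)$ and $g_3=(8x^3-36x)/27$. The function $\sigma_W^*$ is the associated even sigma function belonging to the root $-x/3$. One has $B_0=1+O(t^4)$.

### 2.4. Seiberg–Witten invariants

The function $SW_X$ has finite support and vanishes when $k(K)<0$. It satisfies $SW_X(-K)=(-1)^\chi SW_X(K)$ [Mo, Corollary 6.8.4].

For $j\in\mathbb Z$ we have $k(K+(2j+1)E)=k(K)-j(j+1)/2$. The blow-up formula ([FS2]; [Fr, Theorem 14.1.1]) is
$$SW_{\widetilde X}(K+(2j+1)E)=\begin{cases}SW_X(K)&\text{if } j(j+1)/2\le k(K),\\ 0&\text{otherwise.}\end{cases} \tag{8}$$

### 2.5. One example for each $\chi$

For $\chi\ge2$, the elliptic surface $E(\chi)$ is standard, with $b^+=2\chi-1$. It has a basic class, has simple type in both senses, and satisfies (2) [FS3, §8].

## 3. Amplitudes

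We first rewrite (5) in a form that behaves simply under blow-up. This section does not use (CF).

Let $R=\mathbb C[[q]]$, and let $\mathcal N$ be the $R$-module $\mathbb C((q))/qR$. Each $A\in\mathcal N$ is killed by a power of $q$ and has a well-defined constant term $\langle A\rangle$. The pairing $(f,A)\mapsto\langle fA\rangle$ identifies the kernel of $q^M$ on $\mathcal N$ with the dual of $R/q^MR$. The series $u,\omega,\psi$ are units of $R$.

**Lemma 1.** *(i) The map $A\mapsto\langle e^{\lambda(u-2)}A\rangle$ is a linear bijection $\mathcal N\to\mathbb C[\lambda]$.*

*(ii) If $\langle u^mA\rangle=0$ for all $m\ge0$ of one parity, then $A=0$.*

*Proof.* Both $u-2$ and $u^2-4=256q+\cdots$ vanish to order exactly one. So the powers of either series, with exponents $0,\dots,M-1$, form a basis of $R/q^MR$. The first basis gives (i). The second, with the fact that $u$ is a unit, gives (ii). ∎

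The series $T-\frac12$ and $\omega-1$ lie in $qR$. So multiplication by $\exp\big((T-\frac12)Q(h)+(\omega-1)K\cdot h\big)$ is an automorphism of the space of polynomials in $h$ with coefficients in $\mathcal N$. By Lemma 1(i), there is a unique such polynomial $A^w_K(h)$ with
$$P^w_K(h,\lambda)=\varepsilon(w,K)\Big\langle A^w_K(h)\,e^{\lambda(u-2)+(T-\frac12)Q(h)+(\omega-1)K\cdot h}\Big\rangle. \tag{9}$$
We call $A^w_K$ the *amplitude* of $K$. Equation (5) becomes
$$D^w_+(f(x)e^h)=\sum_K\varepsilon(w,K)\big\langle f(u)\,A^w_K(h)\,e^{TQ(h)+\omega K\cdot h}\big\rangle\qquad(f\in\mathbb C[x]). \tag{10}$$
Conversely, (10) determines the amplitudes, since the functions $e^{K\cdot h}$ are linearly independent over the polynomials.

We have $\varepsilon(w,-K)=(-1)^{w^2}\varepsilon(w,K)$, so (6) gives
$$A^w_{-K}(-h)=(-1)^\chi A^w_K(h). \tag{11}$$

**Lemma 2.** *For $s\in\{0,1\}$, the following identity holds in $R[[t]]$:*
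$$B_s(u,t)=\frac{e^{-Tt^2}}{2\psi}\sum_{j\in\mathbb Z}(-1)^{s(j+1)}q^{j(j+1)/2}e^{-(2j+1)\omega t}.$$

*Proof.* It suffices to prove this for small $p>0$. We use Jacobi's functions
$$\theta_1(z)=-i\sum_j(-1)^jp^{(j+1/2)^2}e^{(2j+1)iz},\qquad \theta_2(z)=\sum_jp^{(j+1/2)^2}e^{(2j+1)iz}$$
and their classical relations with the Weierstrass functions [WW, Chapters 20–21].

Take the period lattice with nome $p$ whose first half-period $\Omega$ satisfies $\pi/(2\Omega)=i\omega$. Its roots $e_1=\wp(\Omega),e_2,e_3$ satisfy
$$e_1-e_2=-\omega^2\theta_4^4=-\theta_4^2/\theta_3^2,\qquad e_1-e_3=-\omega^2\theta_3^4=-\theta_3^2/\theta_4^2 .$$
The sum of these differences is $-u$ and their product is 1. Hence $e_1=-u/3$. With $Y=y+u/3$, the Weierstrass cubic is
$$4Y(Y^2-uY+1)=4y^3-4(u^2/3-1)y-(8u^3-36u)/27 .$$
This is the cubic of §2.3 at $x=u$. For a constant $\gamma$ independent of $t$, the classical formulas give
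$$\sigma_W^*(t)=e^{\gamma t^2}\frac{\theta_2(i\omega t)}{\theta_2(0)},\qquad \sigma_W(t)=e^{\gamma t^2}\frac{\theta_1(i\omega t)}{i\omega\,\theta_1'(0)}.$$

Jacobi's identity $\theta_1'(0)=\theta_2(0)\theta_3\theta_4$ shows that $\omega\theta_1'(0)=\theta_2(0)=2p^{1/4}\psi$. This proves both formulas with $u/6-\gamma$ in place of $T$. Finally, $B_0$ has no $t^2$ term, so
$$\frac u6-\gamma=\frac{\omega^2}{4\psi}\sum_{j\in\mathbb Z}(2j+1)^2q^{j(j+1)/2}=T.\qquad∎$$

**Lemma 3.** *For $s\in\{0,1\}$ and $h\in V_X$, the amplitudes of $\widetilde X$ are*
$$A^{w+sE}_{K+(2j+1)E}(h+tE)=\frac{q^{j(j+1)/2}}{2\psi}\,A^w_K(h).$$

*Proof.* By the uniqueness of the decomposition $D=D_++D_-$, formula (7) also holds for $D_+$. Apply it with $z=f(x)e^h$, and substitute (10) and Lemma 2. Only finitely many $j$ contribute, since the amplitudes are killed by a power of $q$. We have
$$Q(h+tE)=Q(h)-t^2,\qquad (K+(2j+1)E)\cdot(h+tE)=K\cdot h-(2j+1)t,$$
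$$\varepsilon(w+sE,K+(2j+1)E)=(-1)^{s(j+1)}\varepsilon(w,K).$$
The result is therefore (10) for $\widetilde X$, with the stated amplitudes. ∎

## 4. A separation lemma

Call a vector *null* if $Q$ vanishes on it. In a nondegenerate complex quadratic space of dimension at least 3, the null cone is irreducible and spans the space.

**Lemma 4.** *Let $W$ be a nondegenerate complex quadratic space of dimension at least 5. Let $J_0\in W$ be nonzero, and let $J_1,\dots,J_s\in W\setminus\mathbb CJ_0$. Let $F_0,\dots,F_s$ be homogeneous polynomials of degree $r$ on $W$, and let $n\ge r+s(r+1)$. If*
$$\sum_{i=0}^sF_i(h)(J_i\cdot h)^{n-r}=0$$
*for all null $h$, then $F_0(h)=0$ for all null $h$.*

*Proof.* By irreducibility, it suffices to treat null $h$ such that $J_0\cdot h\ne0$ and $h\notin\operatorname{span}(J_0,J_i)$ for all $i$.

The plane spanned by $J_0$ and $h$ is then nondegenerate, and contains no $J_i$ with $i\ge1$. Its orthogonal complement $U$ is nondegenerate of dimension at least 3, and none of these $J_i$ is orthogonal to all of $U$. So there is a null $v\in U$ with $J_i\cdot v\ne0$ for all $i\geq1$.

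Every vector $\xi h+\eta v$ is null. Restrict the given identity to these vectors, and for $i\ge1$ put
$$\partial_i=\partial_\xi-\frac{J_i\cdot h}{J_i\cdot v}\,\partial_\eta .$$
This operator kills $J_i\cdot(\xi h+\eta v)$, so $\partial_i^{r+1}$ kills the $i$-th summand. Hence $L=\prod_{i\ge1}\partial_i^{r+1}$ kills
$$F=\xi^{n-r}F_0(\xi h+\eta v).$$

Suppose $F\ne0$, and let $\xi^{n-d}\eta^d$ be its monomial with the largest $d$. Then $d\le r$. The coefficient of $\eta^d$ in $LF$ is a nonzero multiple of $\partial_\xi^{s(r+1)}\xi^{n-d}$. This is nonzero because $n-d\ge s(r+1)$, a contradiction. Thus $F=0$, and $F_0(h)=0$. ∎

## 5. Isolating one class

**Proposition 5.** *Assume* (4). *Let $X$ be standard, $w\in H^2(X;\mathbb Z)$ and $K\in\operatorname{Char}(X)$.*

*(i) The amplitude $A^w_K$ is independent of $h$. It vanishes if $SW_X(K)=0$.*

*(ii) For every sufficiently large $N$ there is an $n_0$ with the following property. Put $\sigma_N=\sigma-N$. If $n\ge n_0$, $m\ge0$, $b$ is odd, and*
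$$2b^2-3\chi-\sigma_N-n-2m\in4\mathbb Z_{>0}, \tag{12}$$
*then*
$$2\big\langle u^m\omega^n(2\psi)^{-N}A^w_K\big\rangle=SW_X(K)\;a_{n,m}\big(\chi,\ \sigma_N,\ 8k(K)+8\chi+\sigma_N,\ 2b^2,\ 0\big). \tag{13}$$

We will use the following observation about (12). It holds because $2b^2\equiv2\pmod 4$.

$(*)$ *Fix $n\equiv\chi+\sigma_N\pmod2$. There is a parity, determined by $n,\chi,\sigma_N$, such that for each $m\geq 0$ of that parity, condition* (12) *holds for all large odd $b$.*

*Proof of Proposition 5.*

**Step 1: choice of a blow-up.** Let $\mathcal S\subset\operatorname{Char}(X)$ be a finite set containing $\pm K$, all basic classes, and all classes with nonzero amplitude. Choose $M\ge1$ such that $q^M$ kills every $A^w_{K'}$, and such that $k(K')<M$ for every basic $K'$. Let $r\geq 0$ bound the degrees of the amplitudes in $h$.

Choose $\Lambda_0\in H^2(X;\mathbb Z)$ such that
$$w-\Lambda_0\equiv w_2(X)\pmod 2,\qquad \Lambda_0^2-2>|K\cdot\Lambda_0|,\qquad \Lambda_0\notin\operatorname{span}(K,K')\ \text{ for all }K'\in\mathcal S .$$
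To do so, take any $\Lambda_1$ satisfying the congruence. Take an integral $v$ with $v^2>0$ outside these finitely many subspaces, which is possible since $b^+\ge3$. Then $\Lambda_0=\Lambda_1+2tv$ works for every large integer $t$.

Put $\nu=\Lambda_0^2-2\geq 1$. Since $K$ is characteristic, $\nu\equiv K\cdot\Lambda_0\pmod2$. So there are signs $\eta_1,\dots,\eta_\nu\in\{\pm1\}$ with $\sum\eta_i=K\cdot\Lambda_0$.

Let $N\ge\max(M,\nu+2)$, and let $Y=X\#N\overline{\mathbb{CP}}{}^2$, with exceptional classes $E_1,\dots,E_N$. Put
$$\widehat K=K+\sum_{i=1}^NE_i,\qquad \Lambda=\Lambda_0+\sum_{i\le\nu}\eta_iE_i,\qquad \widehat w=w+\sum_{i>\nu}E_i .$$
Then
$$\Lambda^2=2,\qquad \widehat K\cdot\Lambda=0,\qquad \widehat K^2=8k(K)+8\chi+\sigma_N .$$
Moreover $\widehat w-b\Lambda\equiv w_2(Y)\pmod 2$ for every odd $b$. By (8) and Lemma 3,
$$SW_Y(\widehat K)=SW_X(K),\qquad A^{\widehat w}_{\widehat K}\Big(h_0+\sum t_iE_i\Big)=(2\psi)^{-N}A^w_K(h_0)\quad(h_0\in V_X). \tag{14}$$

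Let $\mathcal T$ be the finite set of classes
$$J=K'+\sum_i(2j_i+1)E_i,\qquad K'\in\mathcal S,\qquad \sum_i\tfrac12j_i(j_i+1)<M .$$
By (8) and Lemma 3, $\mathcal T$ contains every class of $Y$ that is basic or has nonzero amplitude. The amplitudes of $Y$ have degree at most $r$.

We claim that
$$\mathcal T\cap\operatorname{span}(\widehat K,\Lambda)=\{\pm\widehat K\}. \tag{15}$$
Suppose $J=\alpha\widehat K+\alpha'\Lambda$ lies in $\mathcal T$. Projecting to $V_X$ gives $K'=\alpha K+\alpha'\Lambda_0$, so $\alpha'=0$ by the choice of $\Lambda_0$. Then $2j_i+1=\alpha$ for every $i$. If $\alpha\ne\pm1$, then $\sum_i\frac12j_i(j_i+1)\ge N\ge M$, which is excluded. This proves (15).

**Step 2: separation.** Let $W=\Lambda^\perp\subset V_Y$. It is nondegenerate, has dimension at least 5, and contains $\widehat K\neq 0$. Put $n_0=r+|\mathcal T|(r+1)$, and let $n\ge n_0$, $m$ and $b$ satisfy (12).

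For null $h\in W$ we compute $D^{\widehat w}_Y(h^nx^m)$ in two ways. The first uses (6) and the part of (10) of degree $n$ in $h$. The second uses (4) with the class $b\Lambda$, for which (3) is exactly (12).

Write $A_{J,d}$ for the part of $A^{\widehat w}_J$ of degree $d$, and put $a_J=a_{n,m}(\chi,\sigma_N,J^2,2b^2,bJ\cdot\Lambda)$. Subtracting the two expressions gives $\sum_{J\in\mathcal T}\Phi_J(h)=0$, where
$$\Phi_J(h)=\varepsilon(\widehat w,J)\left(2\sum_{d=0}^r\frac{n!}{(n-d)!}\big\langle u^m\omega^{n-d}A_{J,d}(h)\big\rangle(J\cdot h)^{n-d}-SW_Y(J)\,a_J\,(J\cdot h)^n\right).$$
Each $\Phi_J$ is $(J\cdot h)^{n-r}$ times a homogeneous polynomial of degree $r$.

Since $\widehat K\cdot\Lambda=0$, we have $a_{-\widehat K}=a_{\widehat K}$. By (11), the symmetry of $SW_Y$, and (1),
$$\Phi_{-\widehat K}=(-1)^{\widehat w^2+\chi+n}\Phi_{\widehat K}=\Phi_{\widehat K}.$$
By (15), no other element of $\mathcal T$ projects orthogonally to a multiple of $\widehat K$ in $W$. Apply Lemma 4 with $J_0=\widehat K$, taking the other $J_i$ to be these projections. It gives
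$$\Phi_{\widehat K}(h)=0\quad\text{for every null }h\in W. \tag{16}$$

**Step 3: leaving the null cone.** Let $h_0\in V_X$ and $y\in\mathbb C$ be arbitrary. We construct a null vector $h=h_0+\sum t_iE_i\in W$ with $\widehat K\cdot h=y$.

First add a multiple of $E_1$ to $h_0$ to make $\Lambda\cdot h=0$. Next add a multiple of $E_N$ to make $\widehat K\cdot h=y$. Finally add a multiple of $E_{N-1}-E_N$ to make $Q(h)=0$. The last step is possible over $\mathbb C$, because this vector has square $-2$ and is orthogonal to both $\Lambda$ and $\widehat K$.

Let $A^w_{K,d}$ be the part of $A^w_K$ of degree $d$. By (14), equation (16) now reads
$$2\sum_{d=0}^r\frac{n!}{(n-d)!}\big\langle u^m\omega^{n-d}(2\psi)^{-N}A^w_{K,d}(h_0)\big\rangle\,y^{n-d}=SW_X(K)\,a_{\widehat K}\,y^n .$$
This holds for all $y$, so we may compare coefficients. For $d\ge1$ we obtain
$$\big\langle u^m\omega^{n-d}(2\psi)^{-N}A^w_{K,d}(h_0)\big\rangle=0 .$$

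The number $n_0$ does not depend on $m$ or $b$. So we may fix $n\geq n_0$ as in $(*)$ and let $m$ run through a whole parity class. Lemma 1(ii) gives $A^w_{K,d}(h_0)=0$ for $d\ge1$. Thus $A^w_K$ is constant.

The coefficient of $y^n$ gives (13). If $SW_X(K)=0$, then (13), $(*)$ and Lemma 1(ii) give $A^w_K=0$. ∎

## 6. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* Fix $\chi\geq 2$. Consider two triples $(X,w,K)$ and $(X',w',K')$, where both manifolds have $b^+=2\chi-1$, both classes are basic, and $k(K)=k(K')=k$. Write $A,A'\in\mathcal N$ for their amplitudes and $\sigma,\sigma'$ for the signatures.

Choose large $N,N'$ with $\sigma-N=\sigma'-N'$. Then choose $n$ as in $(*)$, large enough for both triples. For each $m$ of the appropriate parity and each large odd $b$, the same value of $a_{n,m}$ occurs in (13) for both triples. Lemma 1(ii) gives
$$\frac{(2\psi)^{-N}A}{SW_X(K)}=\frac{(2\psi)^{-N'}A'}{SW_{X'}(K')} .$$
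Multiply by $(2\psi)^{N-\sigma}=(2\psi)^{N'-\sigma'}$. We conclude that
$$\gamma_k:=\frac{(2\psi)^{-\sigma}A^w_K}{SW_X(K)}\in\mathcal N$$
depends only on $\chi$ and $k$. It is defined for those $k$ that occur for some basic class of some standard manifold with this $\chi$. By §2.5, $k=0$ occurs.

Now consider the class $K+3E$ on $\widetilde X$. It has $k(K+3E)=k-1$, and by Lemma 3 its amplitude is $q(2\psi)^{-1}A^w_K$.

- If $k\ge1$, then $SW_{\widetilde X}(K+3E)=SW_X(K)$ by (8). So $k-1$ occurs, and $\gamma_{k-1}=q\gamma_k$.
- If $k=0$, then $K+3E$ is not basic. So $q\gamma_0=0$ by Proposition 5(i).

It follows that $q^{k+1}\gamma_k=0$. Hence $\gamma_k=q^{-k}g_k$ for a unique $g_k\in R/q^{k+1}R$, and $g_k\equiv g_{k-1}\pmod{q^k}$. So there is a series $g\in R$ with $\gamma_k=q^{-k}g$ for every $k$ that occurs. Together with Proposition 5(i), this shows that
$$A^w_K=SW_X(K)\,(2\psi)^\sigma q^{-k(K)}g$$
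for every standard $X$ with this $\chi$, and for all $w$ and $K$.

To find $g(0)$, take $X=E(\chi)$. By KM simple type, $D_X^w((1+\frac x2)e^h)=2D^w_+(e^h)$. Comparing (2) with (10) gives $2^{\sigma+1}g(0)=2^{2-c}$. Since $c=-7\chi-\sigma$, this means $g(0)=2^{1+7\chi}$. Put $G_\chi=g/g(0)$. Then, for every standard $X$ with this $\chi$,
$$A^w_K=2^{1-c}\,SW_X(K)\,q^{-k(K)}\,G_\chi\,\psi^\sigma . \tag{17}$$
Substitute (17) into (10), take the part of degree $n$ in $h$, and apply (6). This is the formula of Theorem A. ∎

*Proof of Corollary B.* By (9) and (17), with $k=k(K)$,
$$P^w_K=2^{1-c}\varepsilon(w,K)SW_X(K)\,[q^k]\Big(G_\chi\psi^\sigma e^{\lambda(u-2)+(T-\frac12)Q(h)+(\omega-1)K\cdot h}\Big).$$
For $k\ge0$, the coefficient of $q^k$ here is $(64\lambda)^k/k!$ plus terms of lower degree in $\lambda$. This proves (a).

By (1), (6) and the uniqueness of the decomposition, $D^w_X$ vanishes on the multiples of $(x^2-4)^r$ if and only if $D^w_+$ does. In (5), inserting $x^2-4$ acts on each $P^w_K$ as $\partial_\lambda(4+\partial_\lambda)$. The operator $4+\partial_\lambda$ is invertible on polynomials. So the vanishing holds exactly when $\partial_\lambda^rP^w_K=0$ for all $K$. Now (b) follows from (a).

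By (b), $D^w_-$ vanishes on the multiples of $(x^2-4)^{\kappa+1}$. It also vanishes on the multiples of some power of $x+2$, and hence on those of $(x+2)^{\kappa+1}$. So only $D^w_+$ contributes to the left side of (c). Apply (10) and (17) with $f=(x^2-4)^\kappa(1+\frac x2)$. Since $f(u)=2^{8\kappa+1}q^\kappa+O(q^{\kappa+1})$, we obtain (c). ∎

**Remarks.**

1. By (17), a single manifold with a basic class $K$ determines $G_\chi$ modulo $q^{k(K)+1}$. So if Theorem A holds for that manifold with a proposed series $G_\chi$, it holds with the same series for all manifolds with the same $b^+$ and no greater order.

2. The proof works within any class of standard manifolds that is closed under blow-up and contains the surfaces $E(\chi)$. In particular, the simple type version of (CF), which is [FL1, Theorem 3.2], already implies (2) for all manifolds of SW simple type in the usual sense. The additional relation used in [FL4] is not needed.

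## 7. Proof of Theorem C

Suppose that every basic class has square at most $\chi-\beta-2$. Choose a nonzero basic class $K$ with $k(K)$ maximal among the nonzero basic classes. If $0$ is the only basic class, take $K=0$. Put $k=k(K)$. Then
$$c-8k=\chi-K^2\ge\beta+2. \tag{18}$$

**Choice of $\Lambda$.** By (18), $\sigma=-7\chi-c<-14$. So the intersection lattice has rank greater than 20. By the classification of indefinite unimodular forms, it has a summand $H\oplus H$, where $H$ is the hyperbolic plane.

Identify $H\oplus H$ with the integer $2\times2$ matrices, with quadratic form $2\det$. The group $SL_2(\mathbb Z)\times SL_2(\mathbb Z)$ acts by isometries and can diagonalize any matrix. So we may assume that the component of $K$ in this summand is diagonal. The antidiagonal matrices then give classes $f_1,f_2\in K^\perp$ with $f_i^2=0$ and $f_1\cdot f_2=1$.

Choose an integral $v$ orthogonal to $K,f_1,f_2$ and lying outside $\operatorname{span}(K,K',f_1,f_2)$ for every basic $K'$. Its square is even, because $K\cdot v=0$. The classes
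$$\Lambda=\alpha f_1+f_2+v\qquad(\alpha\in\mathbb Z)$$
are orthogonal to $K$, lie in no $\operatorname{span}(K,K')$, and realize every even square. We lift them to $H^2(X;\mathbb Z)$.

Let $n\equiv c\pmod 2$ with $0\le n\le c-8k-4$. Choose such a $\Lambda$ with
$$\Lambda^2=n+4k+4-c-4\chi .$$
This number is negative, so $\Lambda^\perp$ is nondegenerate. Put $w=w_0+\Lambda$, where $w_0$ is a fixed integral lift of $w_2(X)$. We have $I(\Lambda)=n+4k+4$, so (3) holds for $m=0,2,\dots,2k$. For these $m$, every basic class $K'\in\mathbb CK$ with $k(K')\le k$ has
$$4\ell\le n+4k+K^2+\Lambda^2+3\chi=2(n+8k+2-c)<0 .$$
Such classes therefore contribute nothing to (4).

**The case $K=0$.** Here $\beta=1$. The symmetry of $SW_X$ forces $\chi$ to be even, so (18) gives $c-8k=\chi\ge4$. We may thus take $n=0$, and (4) gives $D^w_X((x^2-4)^k)=0$. But by Theorem A this number is $\pm2^{2-c+8k}SW_X(0)\ne0$, a contradiction.

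**The case $K\ne0$.** Let $2\rho$ be the number of nonzero basic classes in $\mathbb CK$. Take
$$n=c-8k-4-2i,\qquad 0\le i<\rho .$$
By (18), $n\ge\beta-2\rho$. So $n$ is at least the number of basic classes outside $\mathbb CK$. Also $n\ge1$ if $0$ is basic, so the zero class does not contribute on the null cone.

For null $h\in\Lambda^\perp$, Theorem A gives
$$D^w_X\big((x^2-4)^kh^n\big)=2^{2-c+8k}\sum_{K'\neq0,\ k(K')=k}\varepsilon(w,K')SW_X(K')(K'\cdot h)^n .$$
By (4), the same function is a linear combination of the $(K'\cdot h)^n$ with $K'$ basic and outside $\mathbb CK$. By the choice of $\Lambda$, none of these $K'$ projects to a multiple of $K$ in $\Lambda^\perp$.

Apply Lemma 4 with $r=0$. On $\mathbb CK$, the ratio $\varepsilon(w,K')/\varepsilon(w_0,K')$ is constant, because $\Lambda\cdot K=0$. The terms for $K'$ and $-K'$ are equal, by (1). We obtain
$$\sum_{t>0:\ tK\text{ basic},\ k(tK)=k}\varepsilon(w_0,tK)\,SW_X(tK)\,t^n=0 .$$

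This sum has at most $\rho$ terms, including the one with $t=1$. It vanishes for $\rho$ consecutive values of $n$ of one parity. The Vandermonde determinant in the distinct numbers $t^2$ now gives $SW_X(K)=0$, a contradiction. ∎

The bound is attained by $E(\chi)$, which has $\chi-1$ basic classes, all of square zero.
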